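\documentclass[12pt,oneside]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title[Growth of groups with infinite-dimensional Lie algebras]{On the growth of groups with infinite-dimensional Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group whose rational Lie algebra is infinite-dimensional grows at least as fast as $\exp(n^{2/3})$. This raises the exponent in Grigorchuk's gap theorem from $1/2$ to $2/3$ for residually torsion-free nilpotent groups and for bi-orderable groups. The proof combines the polynomial Freiman--Ruzsa theorem with a diffusion estimate for random walks acting on modules.
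\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $S$. Its \emph{growth function} $\gamma_{G,S}(n)$ counts the elements of word length at most $n$. For non-decreasing functions, $f\preceq g$ means that $f(n)\leq Cg(Cn)$ for some $C$ and all $n$. Comparisons of this kind are insensitive to the choice of $S$, which we then omit from the notation. The lower central series $G=G_1\geq G_2\geq\cdots$ defines the \emph{rational Lie algebra}
\[
L(G)=\bigoplus_{n\geq 1}(G_n/G_{n+1})\otimes\Q .
\]
It is generated in degree one, and it is infinite-dimensional exactly when $G$ has torsion-free nilpotent quotients of arbitrarily large class.

\medskip

The groups of polynomial growth are the virtually nilpotent ones \cite{Gromov}. How slowly the other groups can grow is the first question in the inverse problem for growth functions of groups. Grigorchuk's group \cite{Gri84} has growth $\exp(n^{\alpha+o(1)})$ with $\alpha=0.7674\ldots$ \cite{Bartholdi,EZ}, and groups of growth at most $\exp(n^{3/4+\eps})$ have very recently been announced \cite{ThreeQuarters}. The gap conjecture predicts that there is nothing between polynomial growth and $\exp(\sqrt n)$. Grigorchuk proved this in 1989 for residually-$p$ groups \cite{Gri89}, and his theorem extends to residually nilpotent groups \cite{LM}. Versions with exponents smaller than $1/2$ are known for residually soluble groups, left-orderable groups and other classes; see \cite{Wilson,Gri14,EM,EMST,Reduction}.

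The exponent $1/2$ comes from the growth of Lie algebras. In characteristic zero, the graded algebra of $\Q G$ is the enveloping algebra of $L(G)$ \cite{Quillen}, and it grows no faster than $G$ \cite{Gri89,BG}. If $L(G)$ has growth $n^\alpha$, then its enveloping algebra has growth $\exp(n^{\alpha/(\alpha+1)})$. An infinite-dimensional $L(G)$ grows at least linearly, which gives $\exp(\sqrt n)$. To reach $\exp(n^{2/3})$ in this way, one would need $L(G)$ to grow at least quadratically. But $L(\mathbb Z\wr\mathbb Z)$ has linear growth, and Lie algebras have no gap above linear growth either: Greenfeld \cite{Greenfeld} has shown that finitely generated Lie algebras realize all increasing functions of at most polynomial growth, up to equivalence.

We show that the group nevertheless grows at least as fast as a quadratic Lie algebra would force it to.

\begin{thm}\label{thm:main}
For every $d$ there is $c_d>0$ with the following property. If $G$ is generated by a set $S$ of $d$ elements and $L(G)$ is infinite-dimensional, then
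\[
\gamma_{G,S}(n)\geq\exp\big(c_d\,n^{2/3}\big)\qquad\text{for all }n\geq1 .
\]
\end{thm}

Such a group need not contain a free subsemigroup, so the usual sources of exponential growth are not available. Indeed, Golod's construction \cite{Golod} over $\Q$ gives examples in which every two-generated subgroup is nilpotent.

\begin{cor}\label{cor:classes}
Let $G$ be a finitely generated group which is not virtually nilpotent. Then $\gamma_G(n)\succeq\exp(n^{2/3})$ in each of the following cases:
\begin{enumerate}
\item $G$ is residually torsion-free nilpotent;
\item $G$ is bi-orderable;
\item $G\leq\Aut(A)$, where $A$ is a (possibly non-associative) algebra over a field of characteristic zero, with $\dim A/A^2<\infty$ and $\bigcap_n A^n=0$.
\end{enumerate}
\end{cor}

In the terminology of \cite{Gri14}, these classes satisfy the strong gap conjecture $G^*(2/3)$. To our knowledge, the best exponent previously known for any of them was $1/2$. Case (3) covers automorphism groups of free Lie and free non-unital Jordan algebras of finite rank, and groups of formal or analytic germs of diffeomorphisms in any dimension.

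\medskip

Theorem \ref{thm:main} is deduced from a product theorem which also applies to torsion groups. Call $G$ \emph{wide} if each non-trivial normal subgroup of $G$ has images of unbounded rank in the finite $2$-group quotients of $G$. Grigorchuk's group is an example. Let $G^q$ be the subgroup generated by all $q$-th powers. Logarithms are taken to base $2$.

\begin{thm}\label{thm:product}
For every $m\geq1$ and $0<\eps<1$ there is a constant $C$ with the following property. Let $G$ be a wide group with $d$ generators, let $a\geq2$ be an integer, and let $q\geq Ca\log a$ be a power of $2$. Let $A_1,\dots,A_m$ be non-empty subsets of $G^q$, each of size at most $2^a$. If $g_1,\dots,g_m$ are the endpoints of independent lazy random walks of $T\geq Cda^2$ steps, then
\[
\E\log|g_1A_1g_2A_2\cdots g_mA_m|\geq(1-\eps)\sum_{i=1}^m\log|A_i| .
\]
\end{thm}

We do not settle whether a bi-orderable group can have intermediate growth, a question recorded in \cite{Gri14}. Nor do we improve the exponent $1/2$ for all residually-$p$ groups. The last subsection explains where the argument stops.

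\subsection*{Methodology and credits}
The main external input is the entropic polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}. Cohen and Zakharov \cite{CZ} obtained a structure theorem in the regime of moderate doubling; see also \cite{Park}. Proposition \ref{prop:CZ} is a version of their result for conditional entropies. We prove it in full, since we need one subspace that works for all values of the conditioning variable. That proof uses the sums and fibres of \cite{GGMT}, arranged as in Ar\i kan's polarization tree \cite{Arikan}, and the argument of Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}.

The maximizers used in Lemma \ref{lem:walk} come from the theory of principal partitions \cite{Fujishige}, or equivalently of Harder--Narasimhan filtrations. Lemma \ref{lem:long} adapts a standard argument on powerful groups, going back to Lazard and to Lubotzky and Mann; see \cite{DDMS}. The use of the Carne--Varopoulos inequality to pass from entropy to growth is also standard.

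\section{Preliminaries}

Let $G$ be generated by $s_1,\dots,s_d$, and write $|g|$ for the word length. The \emph{lazy random walk} has step distribution
\[
\mu=\frac1{2d+1}\Big(\delta_1+\sum_{i=1}^d(\delta_{s_i}+\delta_{s_i^{-1}})\Big).
\]

\begin{fact}[Carne \cite{Carne}, Varopoulos \cite{Varopoulos}]\label{fact:CV}
For all $t\geq1$ and $g\in G$, we have $\mu^{*t}(g)\leq2\exp(-|g|^2/2t)$.
\end{fact}

Let $\varpi$ be the augmentation ideal of $\F_2G$. For $N\trianglelefteq G$, put $[N,{}_0G]=N$ and $[N,{}_{j+1}G]=[[N,{}_jG],G]$. Conjugation makes $N/N^2$ a left $\F_2G$-module, and $\varpi^j(N/N^2)$ is the image of $[N,{}_jG]$. The \emph{rank} of a finite group is the least $r$ such that all of its subgroups can be generated by $r$ elements. A finite $2$-group $P$ is \emph{powerful} if $[P,P]\leq P^4$.

\begin{fact}[{\cite[Theorem 2.9]{DDMS}}]\label{fact:powerful}
The rank of a powerful finite $2$-group $P$ equals $\dim_{\F_2}P/P^2$.
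\end{fact}

All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information. We freely use the chain rule, the fact that conditioning does not increase entropy, and submodularity. If $W$ is a subspace of a finite $\F_2$-vector space $V$, then $\pi_W\colon V\to V/W$ is the projection. For a random variable $Z$ in $V$ with an independent copy $Z'$, put $\delta(Z)=H(Z+Z')-H(Z)$. Thus $0\leq\delta(Z)\leq H(Z)$.

\begin{fact}[Polynomial Freiman--Ruzsa theorem]\label{fact:PFR}
For every random variable $Z$ in $V$ there is a subspace $W$ with $H(\pi_WZ)\leq12\,\delta(Z)$ and $\dim W\leq13H(Z)$.
\end{fact}

To see this, apply \cite[Theorem 1.8]{GGMT} to two copies of $Z$. It gives $W$ such that
\[
H(Z+U)-\tfrac12H(Z)-\tfrac12\dim W\leq6\,\delta(Z),
\]
where $U$ is uniform on $W$ and independent of $Z$. Since $H(Z+U)=H(\pi_WZ)+\dim W$, this reads $2H(\pi_WZ)+\dim W-H(Z)\leq12\,\delta(Z)$. Both bounds follow, using $H(Z)\leq H(\pi_WZ)+\dim W$ for the first.

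\section{Modules}

This section proves the abelian form of Theorem \ref{thm:product}.

\begin{prop}\label{prop:module}
For every $\eta>0$ there is a positive integer $K$ with the following property. Let $G$ be a $d$-generated group and $V$ a finite $\F_2G$-module. Let $\zeta$ be a random variable in $V$ with $H(\zeta)\leq a$, where $a$ is a positive integer. Let $g$ be independent of $\zeta$ with law $\mu^{*T}$, where $T\geq4dK^2a^2$. Then there is a submodule $M$ with $\dim M\leq KH(\zeta)$ such that
\[
H(Z+g\zeta\mid g)\geq H(Z)+H(\pi_M\zeta)-\eta\big(H(Z)+H(\zeta)\big)
\]
for every random variable $Z$ in $V$ that is independent of $(g,\zeta)$.
\end{prop}

\noindent\emph{Proof Sketch.}
If adding two independent variables loses a fixed proportion of their entropy, then a subspace of comparable dimension is responsible. We need this for the variable $g\zeta$ conditioned on $g$, with a subspace that does not depend on $g$. It then remains to bound the entropy of $g\zeta$ along a fixed subspace. We follow in time the subspaces that capture the most entropy for their dimension. While they are not invariant, the captured entropy leaks out at a diffusive rate. After $O(a^2)$ steps, only the part held by a small submodule can remain.

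\subsection{Sums of independent sources}
Let $V$ be a finite $\F_2$-vector space. A \emph{source} in $V$ is a pair $\bX=(X\mid A)$ of jointly distributed random variables, with $X$ in $V$. We call $A$ the \emph{label}. A random variable is regarded as a source with a constant label. Put $\pi_W\bX=(\pi_WX\mid A)$ and
\[
h(\bX)=H(X\mid A),\qquad \phi_{\bX}(W)=H(X\mid\pi_WX,A)=h(\bX)-h(\pi_W\bX).
\]
The pair $(\pi_WX,\pi_{W'}X)$ determines $\pi_{W\cap W'}X$, and each of its entries determines $\pi_{W+W'}X$. Submodularity of entropy therefore gives
\begin{equation}\label{eq:super}
\phi_{\bX}(W)+\phi_{\bX}(W')\leq\phi_{\bX}(W\cap W')+\phi_{\bX}(W+W').
\end{equation}
We say that $\bX$ is \emph{$\lambda$-thin} if $\phi_{\bX}(W)\leq\lambda\dim W$ for every subspace $W$.

Given two sources $\bX=(X\mid A)$ and $\bY=(Y\mid B)$, realize them independently and define their \emph{overlap} by
\[
\kappa(\bX,\bY)=h(\bX)+h(\bY)-H(X+Y\mid A,B)=H(Y\mid X+Y,A,B).
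\]
It is symmetric and lies between $0$ and $\min\{h(\bX),h(\bY)\}$. Revealing first $\pi_WY$ and then $Y$ shows that
\begin{equation}\label{eq:overlap}
\kappa(\bX,\bY)\leq\kappa(\pi_W\bX,\pi_W\bY)+\phi_{\bY}(W).
\end{equation}

\begin{prop}\label{prop:CZ}
For every $\eta>0$ there is a constant $\Lambda(\eta)$ such that any two sources $\bX_1,\bX_2$ in $V$ admit a subspace $W$ with
\[
\dim W\leq\Lambda(\eta)\big(h(\bX_1)+h(\bX_2)\big),\qquad
\kappa(\pi_W\bX_1,\pi_W\bX_2)\leq\eta\big(h(\bX_1)+h(\bX_2)\big).
\]
\end{prop}

For the proof, take independent copies $(X_1,A_1),(X_2,A_2)$ of $(X,A)$ and form the sources
\[
\bX^+=(X_1+X_2\mid A_1,A_2),\qquad\bX^-=(X_1\mid X_1+X_2,A_1,A_2).
\]
They satisfy
\begin{equation}\label{eq:polar}
h(\bX^+)+h(\bX^-)=2h(\bX),\qquad\kappa(\bX,\bX)=h(\bX^-)\leq h(\bX)\leq h(\bX^+).
\end{equation}
For a word $\sigma$ in the symbols $+,-$, define $\bX^\sigma$ by applying these operations from left to right. Write $\bX^{(i)}$ for the result of applying $+$ exactly $i$ times, and put
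\[
\iota(\bX)=h(\bX^{+-})-h(\bX^{-+}).
\]

\begin{lem}\label{lem:endgame}
Every source has $\iota(\bX)\geq0$. If $\bX^{-+}$ is $\lambda$-thin, then
\[
h(\bX^{--})\leq36\,\iota(\bX)+26\lambda\,h(\bX).
\]
\end{lem}

\begin{proof}
Take four independent copies $(X_i,A_i)$ of $(X,A)$. Set
\[
P=X_1+X_2,\qquad Q=X_1+X_3,\qquad R=P+Q=X_2+X_3,
\]
and $B=(X_1+X_2+X_3+X_4,A_1,\dots,A_4)$. By symmetry, $H(P\mid B)$, $H(Q\mid B)$ and $H(R\mid B)$ have a common value $e$. Up to renaming labels, $\bX^{+-}=(P\mid B)$ and $\bX^{-+}=(Q\mid P,B)$. Hence $\iota:=\iota(\bX)=I(P:Q\mid B)\geq0$.

Let $Q'$ be a conditionally independent copy of $Q$ given $(P,B)$. Put $R'=P+Q'$ and $D=Q+Q'=R+R'$. Submodularity gives
\[
H(D\mid B)+H(D,Q,R\mid B)\leq H(Q,Q'\mid B)+H(R,R'\mid B)\leq4e,
\]
while $H(D,Q,R\mid B)=H(P,Q,Q'\mid B)=e+2(e-\iota)$. It follows that
\[
H(D\mid P,B)-H(Q\mid P,B)\leq(e+2\iota)-(e-\iota)=3\iota .
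\]
In other words, if $Z_b$ denotes $Q$ conditioned on $(P,B)=b$, then $\E_b\,\delta(Z_b)\leq3\iota$.

Put $\bZ=\bX^{-+}$, and let $W_b$ be the subspace that Fact \ref{fact:PFR} provides for $Z_b$. By \eqref{eq:overlap} and thinness,
\[
h(\bZ^-)=\E_b\,\kappa(Z_b,\bZ)\leq\E_b\big[H(\pi_{W_b}Z_b)+\lambda\dim W_b\big]\leq36\,\iota+13\lambda\,h(\bZ).
\]
By \eqref{eq:polar}, $h(\bZ)\leq2h(\bX^-)\leq2h(\bX)$. Finally, \eqref{eq:polar} and $\iota(\bX^-)\geq0$ give
\[
h(\bX^{--})\leq h(\bX^{--+})\leq h(\bX^{-+-})=h(\bZ^-).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:thin}
Let $r$ be a positive integer and $k=r^2$. If $\bX^{(0)},\dots,\bX^{(k)}$ are $\frac1k$-thin, then $\kappa(\bX,\bX)\leq51\,h(\bX)/r$.
\end{lem}

\begin{proof}
If $\sigma$ contains $i$ plus signs, then $\bX^\sigma$ is a copy of $\bX^{(i)}$ with extra information added to its label. Extra information does not increase $\phi$. So $\bX^\sigma$ is $\frac1k$-thin whenever $i\leq k$.

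Write $h=h(\bX)$, and let $\E_j$ denote the average over all words $\sigma$ of length $j$. By \eqref{eq:polar}, $\E_jh(\bX^\sigma)=h$. Put
\[
\kappa_j=\E_jh(\bX^{\sigma-}),\qquad\iota_j=\E_j\iota(\bX^\sigma),\qquad u_j=\E_jh(\bX^{\sigma--}).
\]
For any source $\bY$, applying \eqref{eq:polar} to $\bY^-$ gives
\begin{equation}\label{eq:step}
h(\bY^{+-})+h(\bY^{--})=2h(\bY^-)+\iota(\bY).
\end{equation}
Thus $\kappa_{j+1}=\kappa_j+\iota_j/2$. Since $0\leq\kappa_j\leq h$, we get $\sum_j\iota_j\leq2h$. Lemma \ref{lem:endgame} now yields $\sum_{j<k}u_j\leq72h+26h=98h$. Splitting this sum into $r$ blocks, we find $j$ with
\begin{equation}\label{eq:block}
u_j+u_{j+1}+\dots+u_{j+r-1}\leq98h/r .
\end{equation}

Next, let $\bY$ be any source and put $x_i=2^{-i}h\big((\bY^{(i)})^-\big)$. By \eqref{eq:polar},
\[
x_i/2=2^{-i}h(\bY^{(i)})-2^{-i-1}h(\bY^{(i+1)}).
\]
Hence $\sum_ix_i\leq2h(\bY)$, and $x_i\leq2h(\bY)/r$ for some $i<r$. By \eqref{eq:step}, we also have $x_i\leq x_{i+1}+2^{-i-1}h\big((\bY^{(i)})^{--}\big)$ for every $i$. Therefore
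\[
h(\bY^-)=x_0\leq\frac{2h(\bY)}r+\frac12\sum_{i<r}2^{-i}h\big((\bY^{(i)})^{--}\big).
\]
Average this inequality over $\bY=\bX^\sigma$, with $\sigma$ of length $j$. The average of the $i$-th term of the sum is the contribution to $u_{j+i}$ of the words ending in $i$ plus signs. So \eqref{eq:block} gives
\[
\kappa(\bX,\bX)=\kappa_0\leq\kappa_j\leq2h/r+49h/r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CZ}]
Let $\bX$ be the source that chooses between $\bX_1$ and $\bX_2$ by a fair coin, with the outcome of the coin recorded in the label. Then
\[
h(\bX)=\tfrac12\big(h(\bX_1)+h(\bX_2)\big),\qquad
\kappa(\pi_W\bX,\pi_W\bX)\geq\tfrac12\kappa(\pi_W\bX_1,\pi_W\bX_2)
\]
for every $W$. Fix an integer $r\geq51/\eta$, put $k=r^2$, and choose $W$ minimizing
\[
\frac{\dim W}k+\sum_{i=0}^kh(\pi_W\bX^{(i)}).
\]
Comparison with the zero subspace gives $\dim W\leq k2^{k+1}h(\bX)$. Comparison with the subspaces containing $W$ shows that $\pi_W\bX^{(i)}=(\pi_W\bX)^{(i)}$ is $\frac1k$-thin in $V/W$ for each $i\leq k$. By Lemma \ref{lem:thin}, $\kappa(\pi_W\bX,\pi_W\bX)\leq\eta h(\bX)$. The proposition follows with $\Lambda(\eta)=k2^k$.
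\end{proof}

\subsection{Random translates}
We now bring in the action of the group.

\begin{lem}\label{lem:walk}
Let $V$ be a finite $\F_2G$-module and let $K,a$ be positive integers. Let $\zeta$ be a random variable in $V$ with $H(\zeta)\leq a$, and let $g$ be independent of $\zeta$ with law $\mu^{*T}$, where $T\geq4dK^2a^2$. Then there is a submodule $M$ with $\dim M\leq KH(\zeta)$ such that every subspace $W$ satisfies
\[
\phi_{(g\zeta\mid g)}(W)\leq\phi_\zeta(M)+\frac2K\dim W .
\]
\end{lem}

\begin{proof}
Put $\psi_t(W)=\sum_x\mu^{*t}(x)\,\phi_\zeta(x^{-1}W)$, so that $\psi_T=\phi_{(g\zeta\mid g)}$. Each $\psi_t$ satisfies \eqref{eq:super}, and
\begin{equation}\label{eq:heat}
\psi_{t+1}(W)=\frac1{2d+1}\Big(\psi_t(W)+\sum_{i=1}^d\big(\psi_t(s_iW)+\psi_t(s_i^{-1}W)\big)\Big).
\end{equation}
For $\lambda\geq1/K$, define
\[
F_t(\lambda)=\max_W\big(\psi_t(W)-\lambda\dim W\big).
\]
Then $0\leq F_t(\lambda)\leq a$, and every maximizer has dimension at most $KH(\zeta)$. The function $F_t(\lambda)$ is non-increasing in $\lambda$, and by \eqref{eq:heat} it is non-increasing in $t$.

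Set $n=Ka$, $\tau=1/(Kn)$ and $\lambda_i=1/K+i\tau$. We claim that, for some $0\leq t<T$ and $1\leq i\leq n$, the maximum $F_{t+1}(\lambda_i)$ is attained at a submodule.

Suppose not. Fix $t$ and $i$, and let $W$ attain $F_{t+1}(\lambda_i)$. Choose a generator $s$ with $sW\neq W$, and put $\beta_{t,i}=F_t(\lambda_i)-F_{t+1}(\lambda_i)$. As $W'$ runs over the $2d+1$ translates of $W$ in \eqref{eq:heat}, the numbers $F_t(\lambda_i)-\psi_t(W')+\lambda_i\dim W'$ are non-negative, with mean $\beta_{t,i}$. Hence
\[
\psi_t(W)+\psi_t(sW)-2\lambda_i\dim W\geq2F_t(\lambda_i)-3d\,\beta_{t,i}.
\]
Test $F_t(\lambda_{i-1})$ on $W+sW$ and $F_t(\lambda_{i+1})$ on $W\cap sW$. The dimensions of these two subspaces add up to $2\dim W$ and differ by at least $2$. By \eqref{eq:super}, we obtain
\begin{equation}\label{eq:second}
F_t(\lambda_{i-1})-2F_t(\lambda_i)+F_t(\lambda_{i+1})+3d\,\beta_{t,i}\geq2\tau .
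\end{equation}
For fixed $t$, the second differences in \eqref{eq:second} telescope, and their sum over $1\leq i\leq n$ is at most $F_t(\lambda_0)-F_t(\lambda_1)$. This is at most $\tau n$, since a maximizer at $\lambda_0$ has dimension at most $n$. For fixed $i$, we have $\sum_t\beta_{t,i}\leq a$. Summing \eqref{eq:second} over all $t$ and $i$ therefore gives
\[
\tau nT+3dna\geq2\tau nT .
\]
Thus $T\leq3da/\tau=3dK^2a^2$, a contradiction.

Let $M$ be a submodule attaining $F_{t+1}(\lambda_i)$. Since $M$ is invariant, $\psi_{t+1}(M)=\phi_\zeta(M)$. For every $W$,
\[
\psi_T(W)-\lambda_i\dim W\leq F_T(\lambda_i)\leq F_{t+1}(\lambda_i)\leq\phi_\zeta(M),
\]
and $\lambda_i\leq2/K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:module}]
Let $\Lambda=\Lambda(\eta/2)$ and fix an integer $K\geq4\Lambda/\eta$. Take $M$ from Lemma \ref{lem:walk}. Given $Z$, put $e=H(Z)+H(\zeta)$ and $\bY=(g\zeta\mid g)$, and note that $h(\bY)=H(\zeta)$. Let $W$ be the subspace that Proposition \ref{prop:CZ} provides for $Z$ and $\bY$, with parameter $\eta/2$. By \eqref{eq:overlap},
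\[
\kappa(Z,\bY)\leq\frac\eta2e+\phi_\zeta(M)+\frac{2\Lambda}Ke\leq\phi_\zeta(M)+\eta e .
\]
This is the assertion, because $\kappa(Z,\bY)=e-H(Z+g\zeta\mid g)$ and $\phi_\zeta(M)=H(\zeta)-H(\pi_M\zeta)$.
\end{proof}

\section{Groups}

We turn to Theorems \ref{thm:product} and \ref{thm:main}.

\medskip

\noindent\emph{Proof Sketch.}
In a wide group, a non-trivial normal subgroup $N\leq G^q$ gives a module $N/N^2$ of Loewy length at least $q/2$. Sets of logarithmic size much smaller than $q$ therefore have room to spread in it. We reveal random elements of $A_1,\dots,A_m$ one abelian section at a time, choosing each section so that small submodules hold little of the entropy. Proposition \ref{prop:module} and the chain rule then give Theorem \ref{thm:product}.

To apply it, we must move a ball into $G^q$ cheaply. If roots are unique and the centre is trivial, the maps $x\mapsto xs_i^qx^{-1}$ do so. The price is a constant factor, which a long enough product recovers. What is left is the length of the elements $g_i$. Unless the group already grows fast, a walk of $O(a^2)$ steps travels a distance $O(a^{3/2})$, and this gives the exponent $2/3$.

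\subsection{Wide groups}

\begin{lem}\label{lem:quotient}
Let $G$ be finitely generated with $L(G)$ infinite-dimensional. Then $G$ has an infinite wide quotient with trivial centre, in which $x^2=y^2$ implies $x=y$.
\end{lem}

\begin{proof}
For $R\trianglelefteq G$, the degree $n$ component of $L(G/R)$ is the quotient of the degree $n$ component of $L(G)$ by the span of the image of $R\cap G_n$. These components are finite-dimensional, and $L(G/R)$ is infinite-dimensional if and only if none of its components vanishes. So this property of $R$ passes to unions of chains. By Zorn's lemma we may replace $G$ by a quotient, and assume that every proper quotient of $G$ has a finite-dimensional Lie algebra.

The dimension of $L(G)$ is the supremum of the Hirsch lengths of the torsion-free nilpotent quotients of $G$. Factoring out the intersection of the kernels of these quotients does not change it, so $G$ is residually torsion-free nilpotent. In particular, roots are unique in $G$, as they are in every torsion-free nilpotent group. Factoring out a cyclic central subgroup lowers the Hirsch length of each $G/G_n$ by at most one, so the centre of $G$ is trivial.

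Suppose that the images of $N\trianglelefteq G$ in the finite $2$-group quotients of $G$ all have rank at most $r$. Let $\Gamma$ be a torsion-free nilpotent quotient of $G$, and let $N_\Gamma$ be the image of $N$. The closure of $N_\Gamma$ in the pro-$2$ completion of $\Gamma$ has rank at most $r$. As $\Gamma$ is finitely generated and nilpotent, this closure is the pro-$2$ completion of $N_\Gamma$, a $2$-adic analytic group whose dimension is the Hirsch length of $N_\Gamma$. Dimension is at most rank \cite{DDMS}, so $N_\Gamma$ has Hirsch length at most $r$.

Intersecting $N_\Gamma$ with the upper central series of $\Gamma$ gives a chain with torsion-free factors, which increases strictly until it reaches $N_\Gamma$. Hence $[N_\Gamma,{}_r\Gamma]=1$. This holds for every $\Gamma$, so $[N,{}_rG]=1$. As the centre is trivial, $N=1$. Thus $G$ is wide.
\end{proof}

\begin{lem}\label{lem:long}
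Let $G$ be finitely generated and wide, and let $q=2\ell\geq4$ be a power of $2$. Let $N\neq1$ be the normal closure of a finite subset of $G^q$. Then the module $U=N/N^2[N,{}_\ell G]$ is finite, and $\varpi^{\ell-1}U\neq0$.
\end{lem}

\begin{proof}
The module $U$ is finitely generated over the finite ring $\F_2G/\varpi^\ell$, so it is finite. Suppose that $\varpi^{\ell-1}U=0$. Let $P$ be a finite $2$-group quotient of $G$, let $B$ be the image of $N$ in $P$, and put $B'=[B,B]$. Then $\varpi^{\ell-1}(B/B^2)=\varpi^\ell(B/B^2)$. Since $\varpi$ acts nilpotently on $B/B^2$, both sides vanish. In particular, $B/B^2$ is a quotient of $U$.

We show that $B$ is powerful. Work for the moment modulo $B^4(B')^2[B',P]$, so that $B$ has exponent dividing $4$, and $B'$ is central in $P$ of exponent dividing $2$. Squares are then central in $B$, and $E=B^2$ is an elementary abelian group containing $B'$. Squaring induces a surjective module homomorphism $B/E\to E/B'$. Thus $\varpi^{\ell-1}$ annihilates $E/B'$, and $\varpi^\ell$ annihilates $E$.

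Let $g\in P$. Since $g^\ell-1=(g-1)^\ell$ in $\F_2P$, the element $u=g^\ell$ acts trivially on both $B/E$ and $E$. For $x\in B$ we thus have $uxu^{-1}=xe$ with $e\in E$, and then $u^2xu^{-2}=xe^2=x$. So $P^q$ centralizes $B$. As $B\leq P^q$, the group $B$ is abelian.

In the original group $P$, this says that $B'\leq B^4(B')^2[B',P]$. A non-trivial normal subgroup $D$ of a finite $2$-group $Q$ properly contains $D^2[D,Q]$. Applying this in $P/B^4$ gives $B'\leq B^4$, as required.

By Fact \ref{fact:powerful}, $B$ has rank at most $\dim U$. This bound does not depend on $P$, which contradicts wideness.
\end{proof}

\subsection{Products of subsets of $G^q$}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $K$ be given by Proposition \ref{prop:module} for $\eta=\eps/(2m)$. Put $\theta=1-\eps/2$ and $J=Ka$, and let $k$ be the least positive integer with $\theta^kma<1/K$. Then $k=O_{m,\eps}(\log a)$. We can therefore choose $C=C(m,\eps)$ so that the hypotheses imply
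\[
T\geq4dK^2a^2\qquad\text{and}\qquad kJ\leq\ell-1,\quad\text{where }\ell=q/2 .
\]

Let $X_i$ be uniform on $A_i$, with $X_1,\dots,X_m,g_1,\dots,g_m$ independent. Put $\bg=(g_1,\dots,g_m)$ and $Y=g_1X_1\cdots g_mX_m$. It suffices to prove that
\begin{equation}\label{eq:goal}
H(Y\mid\bg)\geq(1-\eps)\sum_iH(X_i).
\end{equation}
Keeping $a,q,T$ fixed, we use induction on $\sum_i|A_i|$. The case in which every $A_i$ is a singleton is trivial, so we exclude it.

\medskip

\noindent\emph{Step I: choosing a section.}
Fix $b_i\in A_i$ and write $X_i=n_ib_i$. Let $N$ be the normal closure of $\bigcup_iA_ib_i^{-1}$, so that $1\neq N\leq G^q$. Let $U$ be the module of Lemma \ref{lem:long}, and let $\xi_i$ be the image of $n_i$ in $U$. Consider the submodules $U_j=\{u\in U:\varpi^ju=0\}$ and the numbers
\[
e(j)=\sum_iH(\pi_{U_j}\xi_i)\leq ma .
\]
Each $\xi_i$ takes the value $0$, and the values of $\xi_1,\dots,\xi_m$ together generate $U$ as a module. By Lemma \ref{lem:long}, $U_j\neq U$ for $j\leq\ell-1$. Hence $e(j)>0$ for these $j$.

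If $e(j+J)\geq\theta e(j)$ for some $j\in\{0,J,\dots,(k-1)J\}$, fix such a $j$. Otherwise put $j=kJ$; in this case $e(j)\leq\theta^kma<1/K$. Set
\[
V=U/U_j,\qquad\zeta_i=\pi_{U_j}\xi_i,\qquad e=e(j)=\sum_iH(\zeta_i)>0 .
\]
Let $M_i\leq V$ be the submodule that Proposition \ref{prop:module} provides for $\zeta_i$. We claim that
\begin{equation}\label{eq:kept}
\sum_iH(\pi_{M_i}\zeta_i)\geq\theta e .
\end{equation}
In the first case, $\dim M_i\leq J$ and $\varpi$ acts nilpotently on $M_i$. Hence $\varpi^JM_i=0$, that is, $M_i\leq U_{j+J}/U_j$. The left side of \eqref{eq:kept} is therefore at least $e(j+J)\geq\theta e$. In the second case, $\dim M_i\leq Ke<1$, so all $M_i$ vanish and \eqref{eq:kept} holds again.

\medskip

\noindent\emph{Step II: entropy in the section.}
Put $w_i=g_1b_1\cdots g_{i-1}b_{i-1}$ and $v_i=w_ig_i$. Then
\[
Y=(v_1n_1v_1^{-1})(v_2n_2v_2^{-1})\cdots(v_mn_mv_m^{-1})\,v_mb_m .
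\]
Define $\Sigma_i=v_1\zeta_1+\dots+v_i\zeta_i\in V$, with $\Sigma_0=0$. The displayed formula shows that $\Sigma_m$ is a function of $(Y,\bg)$.

Fix $g_1,\dots,g_{i-1}$. Then $w_i$ is fixed, and $w_i^{-1}\Sigma_i=Z+g_i\zeta_i$ with $Z=w_i^{-1}\Sigma_{i-1}$. The variable $Z$ is a function of $\zeta_1,\dots,\zeta_{i-1}$. So it is independent of $(g_i,\zeta_i)$, and $H(Z)+H(\zeta_i)\leq e$. Applying Proposition \ref{prop:module} and averaging over $g_1,\dots,g_{i-1}$, we get
\[
H(\Sigma_i\mid\bg)\geq H(\Sigma_{i-1}\mid\bg)+H(\pi_{M_i}\zeta_i)-\eta e .
\]
Summing over $i$ and using \eqref{eq:kept} gives
\begin{equation}\label{eq:section}
H(\Sigma_m\mid\bg)\geq(\theta-m\eta)e=(1-\eps)\sum_iH(\zeta_i).
\end{equation}

\medskip

\noindent\emph{Step III: entropy below the section.}
The variable $\Sigma_m$ is also a function of $(\zeta_1,\dots,\zeta_m,\bg)$. Consequently,
\[
H(Y\mid\bg)=H(\Sigma_m\mid\bg)+H(Y\mid\Sigma_m,\bg)\geq H(\Sigma_m\mid\bg)+H(Y\mid\zeta_1,\dots,\zeta_m,\bg).
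\]
Given any values of $\zeta_1,\dots,\zeta_m$, the $X_i$ are independent and uniform on subsets of the $A_i$. They remain independent of $\bg$, whose law is unchanged. Since $e>0$, some $\zeta_i$ is not constant, so at least one of these subsets is proper. The induction hypothesis gives
\[
H(Y\mid\zeta_1,\dots,\zeta_m,\bg)\geq(1-\eps)\sum_iH(X_i\mid\zeta_i).
\]
Adding \eqref{eq:section} proves \eqref{eq:goal}.
\end{proof}

\subsection{The lower bound on growth}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Growth does not increase under quotients, so we may assume that $G=\langle s_1,\dots,s_d\rangle$ has the properties listed in Lemma \ref{lem:quotient}. Write $\gamma=\gamma_{G,S}$, and let $\rho(x)$ be the least $n$ with $\gamma(n)\geq2^x$. Since $G$ is infinite, $\rho(x)\leq2^x$. Put
\[
b=64d^2,\qquad m=2db,
\]
and let $C$ be an integer for which Theorem \ref{thm:product} holds with this $m$ and with $\eps=1/4$. The constants $C,C_1,C_2,C_3$ depend only on $d$. Fix an integer $a\geq2$. Let $T=Cda^2$, and let $q$ be the least power of $2$ with $q\geq Ca\log a$.

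\medskip

\noindent\emph{Step I: a large subset of $G^q$.}
The map
\[
x\longmapsto(xs_1^qx^{-1},\dots,xs_d^qx^{-1})
\]
is injective. Indeed, if $x$ and $y$ have the same image, then uniqueness of square roots gives $xs_ix^{-1}=ys_iy^{-1}$ for all $i$. So $y^{-1}x$ is central, and hence trivial.

On the ball of radius $\rho(da)$, one of the $d$ coordinates of this map must take at least $2^a$ values. We obtain a set $A\subseteq G^q$ of exactly $2^a$ elements, each of length at most $2\rho(da)+q$.

\medskip

\noindent\emph{Step II: a recursive inequality.}
Let $r=\lceil C_1a^{3/2}\rceil$, where $C_1$ is so large that
\[
2T\cdot2^{ma}\exp(-r^2/2T)\leq\frac1{4m}\qquad\text{for every }a\geq2 .
\]
Such a constant exists because $r^2/2T\geq C_1^2a/(2Cd)$. We claim that
\begin{equation}\label{eq:recursion}
\rho(ma/2)\leq m\big(r+2\rho(da)+q\big).
\end{equation}
This is clear if $\gamma(r)>2^{ma}$, so assume that $\gamma(r)\leq2^{ma}$. A walk of $T$ steps that ends outside the ball of radius $r$ visits the sphere of radius $r$ at some time $t\leq T$. By Fact \ref{fact:CV} and the choice of $C_1$, this has probability at most $1/(4m)$. So with probability at least $3/4$, all of $g_1,\dots,g_m$ have length at most $r$.

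The random variable $\log|g_1A\cdots g_mA|$ never exceeds $ma$. By Theorem \ref{thm:product}, its mean is at least $\frac34ma$, and the tuples containing a long $g_i$ contribute at most $\frac14ma$ to this mean. Hence there are $g_1,\dots,g_m$ of length at most $r$ with $|g_1A\cdots g_mA|\geq2^{ma/2}$. This proves \eqref{eq:recursion}.

\medskip

\noindent\emph{Step III: iteration.}
We have $2m=4db=\frac12b^{3/2}$ and $m(r+q)\leq C_2a^{3/2}$. So \eqref{eq:recursion} becomes
\[
\rho(dab)\leq\tfrac12b^{3/2}\rho(da)+C_2a^{3/2}.
\]
Take $a=b^k$ with $k\geq1$. The numbers $y_k=b^{-3k/2}\rho(db^k)$ satisfy $y_{k+1}\leq\frac12y_k+C_2$ and $y_1\leq2^{db}$, so they are bounded by a constant $C_3$.

Given $n\geq C_3b^{3/2}$, let $k$ be maximal with $C_3b^{3k/2}\leq n$. Then $\rho(db^k)\leq n$, and
\[
\log\gamma(n)\geq db^k\geq b^{-1}(n/C_3)^{2/3}.
\]
For the remaining $n\geq1$ we have $\gamma(n)\geq2$, and it suffices to decrease $c_d$.
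\end{proof}

For the corollary we need three classical results about a finitely generated group $G$ of subexponential growth. If $G$ is soluble, then it is virtually nilpotent \cite{Milnor,Wolf}. By \cite{Tits}, the same is true if $G$ is linear. If $N\trianglelefteq G$ and $G/N$ is soluble, then $N$ is finitely generated \cite{Rosset}.

\begin{proof}[Proof of Corollary \ref{cor:classes}]
(1) If $L(G)$ were finite-dimensional, the torsion-free nilpotent quotients of $G$ would have bounded class, and $G$ would be nilpotent. So Theorem \ref{thm:main} applies.

In the other two cases we may assume that $G$ has subexponential growth.

(2) Fix a bi-invariant order; see \cite{KK} for the facts on ordered groups used here. We construct finitely generated normal convex subgroups $G=N_0>N_1>\cdots$. Suppose that $N_i\neq1$. Convex subgroups form a chain and $N_i$ is finitely generated, so $N_i$ has a largest proper convex subgroup $N_{i+1}$. It is normal in $G$. By H\"older's theorem, $N_i/N_{i+1}$ is an ordered subgroup of $\mathbb R$. Hence $G/N_{i+1}$ is soluble, and $N_{i+1}$ is finitely generated.

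The group $G$ acts on $N_i/N_{i+1}$ by order-preserving automorphisms, which are multiplications by positive real numbers. Since $G/N_{i+1}$ is virtually nilpotent, a subgroup of finite index acts unipotently, and hence trivially. The multiplicative group of positive reals is torsion-free, so all of $G$ acts trivially. It follows that $G/N_i$ is torsion-free nilpotent of Hirsch length at least $i$. The chain does not terminate, because $G$ is not nilpotent. Thus $L(G)$ is infinite-dimensional.

(3) After passing to a subgroup of finite index, we may assume that the image of $G$ in $\GL(A/A^2)$ is nilpotent. The kernel $N$ is then finitely generated. It acts trivially on each $A^n/A^{n+1}$, hence unitriangularly on each of the finite-dimensional spaces $A/A^n$. So $N$ is residually torsion-free nilpotent. If $N$ were nilpotent, then $G$ would be soluble and thus virtually nilpotent. Therefore $L(N)$ is infinite-dimensional, and $\gamma_G(n)\succeq\gamma_N(n)\succeq\exp(n^{2/3})$.
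\end{proof}

\subsection*{Where the argument stops}
The exponent $2/3$ is dictated by one term of \eqref{eq:recursion}, the length $r=O(a^{3/2})$ of the elements $g_i$. If Lemma \ref{lem:walk} held in the sections used above for some distribution on elements of length $a^{1+o(1)}$, the same recursion with large $m$ would give the lower bound $\exp(n^{1-o(1)})$. We do not know whether this is possible, and we have no reason to think that $2/3$ is optimal in Theorem \ref{thm:main}.

Apart from providing a wide quotient, characteristic zero enters only in Step I of the proof of Theorem \ref{thm:main}. In a torsion group the map used there is eventually constant. Steps II and III show that a wide group has growth $\succeq\exp(n^{2/3})$ as soon as, for some fixed $D$ and all the relevant $a$ and $q$, the subgroup $G^q$ contains $2^a$ elements of length at most $D\rho(Da)+O(a^{3/2})$; one only has to enlarge $b$ and $m$ in terms of $D$. Finding such sets in torsion groups would be a route to Grigorchuk's question \cite{Gri11} of whether a residually-$p$ group can have growth equivalent to $\exp(\sqrt n)$, at least for $p=2$.

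\end{document}
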